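# Global regularity and path-by-path uniqueness for the inviscid Boussinesq equations with spatially constant transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the two-dimensional Boussinesq equations, without viscosity or heat diffusion, become globally well posed when the temperature is also transported by a spatially constant Brownian motion of arbitrarily small intensity. Classical solutions, which can blow up in the absence of noise, are almost surely global. For bounded initial vorticity and a discontinuous initial temperature, such as a patch, there is a global solution with bounded vorticity, and it is unique path by path. Without noise, a patch admits no such solution even for a short time.

## 1. Introduction

Let $W$ be a Brownian motion in $\mathbb R^2$ with $W_0=0$ and a positive definite covariance matrix $a$. We study the system

$$
\begin{aligned}
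&\partial_tu+u\cdot\nabla u+\nabla \pi=\theta e_2+f,\qquad \operatorname{div}u=0,\\
&\mathrm d\theta+u\cdot\nabla\theta\,\mathrm dt+\nabla\theta\circ\mathrm dW=g\,\mathrm dt
\end{aligned}\tag{1.1}
$$

on $\mathbb R^2$. Here $u$ is the velocity, $\pi$ the pressure, $\theta$ the temperature, $e_2=(0,1)$, and $f,g$ are deterministic forces. The vorticity $\omega=\operatorname{curl}u$ satisfies

$$
\partial_t\omega+u\cdot\nabla\omega=\partial_1\theta+\operatorname{curl}f.\tag{1.2}
$$

Vorticity and temperature are carried, respectively, by the flows

$$
X_t(x)=x+\int_0^tu_r(X_r(x))\,\mathrm dr,\qquad \Phi_t(x)=x+\int_0^tu_r(\Phi_r(x))\,\mathrm dr+W_t.\tag{1.3}
$$

If $g=0$, then $\theta_t$ is a rearrangement of $\theta_0$. The noise therefore neither dissipates nor smooths the temperature.

The second equation in (1.3) is the basic example of *regularization by noise*. For a rough deterministic drift it has a unique strong solution [Zvo, KR], and it generates a flow of diffeomorphisms if the drift is bounded and Hölder continuous [FGP]. For bounded drifts, Davie [Dav] proved *path-by-path uniqueness*: for almost every path of $W$ there is only one solution, adapted or not. Anzeletti, Lê and Ling [ALL] extended this to the Krylov–Röckner class and proved strong completeness. Further extensions are given in [BLM, HL].

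A principal aim of this theory is to regularize nonlinear equations of fluid dynamics [Fla]. There the drift depends on the noise, and the results above do not apply. Their exceptional sets depend on the drift (see [ALL, Section 2]), and a drift of the form $b(x-W_t)$ cancels the noise altogether. This is why spatially constant noise has no effect on the Euler equations, compare [FGP, Section 6.2], and later work on fluids has turned to noises with a rich spatial structure.

We show that the constant noise does regularize a fluid in which two transported quantities are coupled. Precise statements are in Theorems 2.2 and 2.3.

**Theorem.** *For every positive definite $a$, classical solutions of (1.1) are almost surely global. If $f=g=0$, $u_0\in L^2$, $\omega_0\in L^2\cap L^\infty$ and $\theta_0\in H^\sigma\cap L^\infty$ for some $\sigma>0$, then for almost every path of $W$ there is exactly one solution with vorticity in $L^2\cap L^\infty$, and it is global.*

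The theorem has the following consequences, the last two of which are developed in Section 6.

1. *Prevention of blow-up.* Without noise, $C^{1,\alpha}$ solutions on $\mathbb R^2$ can blow up [EP], and blow-up also occurs under smooth forces [AB]. Theorem 2.2 covers every $\alpha\in(0,1)$ and allows forces in both equations.
2. *Temperature patches.* A regular interface between hot and cold fluid remains regular for all time and creates no vortex sheet, even where it is Rayleigh–Taylor unstable.
3. *Noise in both equations.* Only the relative motion of the two fields matters. In particular, the noise may act on the velocity alone.

**Discussion on the literature.** Local well-posedness of the deterministic system in Hölder spaces is proved in [CKN]. Besides [EP, AB], blow-up from smooth data is known in the presence of a boundary [CH]. For the unstable flat interface in a box there are infinitely many bounded weak solutions satisfying an energy inequality [GK]. With heat diffusion the system is globally well posed [Cha, DP, HKR]. For transport noise without diffusion, local well-posedness and blow-up criteria are established in [AO].

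For other fluid equations, suitably chosen strong transport noise prevents or delays blow-up with high probability [FL, Agr]; see also [JR] for pseudo-transport noise. Spatially rough Kraichnan noise restores uniqueness in some two-dimensional models [CM, GL]. Superlinear Itô noise prevents blow-up almost surely [BMX]. The noise in (1.1) is linear, conservative, constant in space and independent of the data. To our knowledge, such a noise was not previously known to prevent blow-up in an inviscid fluid.

The proof uses the noise in both directions of the coupling. First, the temperature moves like a Brownian motion relative to the fluid particles. The integral $\int_0^t\partial_1\theta_r(X_r)\,\mathrm dr$ is thus of the kind estimated by Davie, and we bound it without any derivative of $\theta$. Second, the velocity is then Lipschitz in time with values in $L^p$, so it cannot follow the Brownian path. This gives a bound on $\nabla\Phi$, and hence on $\nabla\theta$. For path-by-path uniqueness we prove a Davie estimate in operator norm, which applies to non-adapted perturbations.

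Several ingredients come from earlier work. We use the Itô–Tanaka trick of [FGP] and a linearized form of Zvonkin's transformation; other approaches to random drifts are in [CG, DR]. Adding a Fourier multiplier of $\theta$ to $\omega$ is the device of [HKR] for the diffusive system. The uniqueness proofs build on [Yud, Loe, Dav], and the operator bound uses the trace moment method behind noncommutative martingale inequalities [PX].

**Structure of paper.** Section 2 states the results. Section 3 contains the Davie estimates, and Section 4 the bounds on $\nabla\Phi$ and $\|\omega\|_\infty$. The main results are proved in Section 5 and applied in Section 6. Appendix A collects the deterministic local theory.

**Frequently used notation.** We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^2)$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing. We set $\|\cdot\|_{2,\infty}=\|\cdot\|_2+\|\cdot\|_\infty$ and $\mathcal X^\alpha=H^1\cap C^{1,\alpha}$, where Hölder norms include the supremum norm. The Leray projection is $\mathsf P$, and $\Pi_N$ is the Fourier projection onto $\{|\xi|\le N\}$. Matrices carry the operator norm. We put

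$$
\mathcal A=\tfrac12\sum_{i,j}a_{ij}\partial_i\partial_j,\qquad G=(1-\mathcal A)^{-1},\qquad \mathcal R=\partial_1G .
$$

For divergence-free $u\in L^2$ we use the standard bounds

$$
\begin{gathered}
\|\nabla u\|_p\le Cp\|\omega\|_p\quad(2\le p<\infty),\qquad \|u\|_\infty\le C(\|u\|_2+\|\omega\|_4),\\
|u(x)-u(y)|\le C(\|u\|_2+\|\omega\|_\infty)\,\mu(|x-y|),
\end{gathered}\tag{1.4}
$$

where $\mu(s)=s\log(e+1/s)$ is increasing and concave. The filtration $(\mathcal F_t)$ satisfies the usual conditions, $W$ is a Brownian motion with respect to it, and $\mathbb E_t=\mathbb E[\,\cdot\,|\mathcal F_t]$. Constants may always depend on $a$ and on the time horizon $T$.

## 2. Main results

The change of variables $\tilde\theta_t=\theta_t(\cdot+W_t)$ removes the stochastic integral, so (1.1) makes sense for each continuous path.

**Definition 2.1.** Fix a path of $W$. A *weak solution* is a pair $(u,\theta)$, locally bounded in time with values in $L^2\cap L^\infty$, such that $\operatorname{div}u=0$ and, in $H^{-1}$ for every $t$,

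$$
\begin{aligned}
u_t&=u_0+\int_0^t\mathsf P\big(\theta_re_2+f_r-\operatorname{div}(u_r\otimes u_r)\big)\,\mathrm dr,\\
\tilde\theta_t&=\theta_0+\int_0^t\big(g_r-\operatorname{div}(u_r\theta_r)\big)(\cdot+W_r)\,\mathrm dr .
\end{aligned}\tag{2.1}
$$

It is *admissible* if, for every $t$,

$$
\|u_t\|_2^2\le\|u_0\|_2^2+2\int_0^t\langle\theta_re_2+f_r,u_r\rangle\,\mathrm dr,\qquad
\|\theta_t\|_2^2\le\|\theta_0\|_2^2+2\int_0^t\langle g_r,\theta_r\rangle\,\mathrm dr .
$$

It is a *Yudovich solution* if $\omega$ is locally bounded in time in $L^2\cap L^\infty$. It is *classical* if $(u,\theta)$ is locally bounded in time in $\mathcal X^\alpha$.

For adapted processes, (2.1) is equivalent to the Stratonovich system (1.1) by Itô's formula. A classical solution is a Yudovich solution. For a Yudovich solution $u$ is log-Lipschitz by (1.4), so $X_t$ and $\Phi_t$ are measure-preserving homeomorphisms. By [DL], such a solution is admissible and satisfies

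$$
\theta_t\circ\Phi_t=\theta_0+\int_0^tg_r\circ\Phi_r\,\mathrm dr.\tag{2.2}
$$

**Theorem 2.2.** *Let $\alpha\in(0,1)$ and $u_0,\theta_0\in\mathcal X^\alpha$ with $\operatorname{div}u_0=0$. Let $f,g$ be measurable and locally bounded in time in $\mathcal X^\alpha$. On an event of full probability the following hold.*

*(A) [Global regularity] System (1.1) has a classical solution on $[0,\infty)$. If the data lie in $H^k$ for an integer $k\ge3$ and the forces are locally bounded in $H^k$, then the solution is locally bounded in $H^k$.*

*(B) [Path-by-path uniqueness] Every admissible weak solution with the same data coincides with it.*

*This solution is adapted to the filtration of $W$.*

**Theorem 2.3.** *Let $f=g=0$. Let $u_0\in L^2$ be divergence-free with $\omega_0\in L^2\cap L^\infty$, and let $\theta_0\in H^\sigma\cap L^\infty$ for some $\sigma\in(0,1]$.*

*(A) [Global existence] There is a process $(u,\theta)$, adapted to the filtration of $W$, which is almost surely a Yudovich solution on $[0,\infty)$. Almost surely, $\Phi_t$ is a $C^{1,\beta}$ diffeomorphism for all $t\ge0$ and $\beta\in(0,1)$, and $\|\nabla\Phi_t\|_{C^\beta}$ is locally bounded in time.*

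*(B) [Path-by-path uniqueness] On an event of full probability, every Yudovich solution with the same data coincides with $(u,\theta)$.*

*(C) [Weak–strong uniqueness] Every adapted admissible weak solution with the same data is indistinguishable from $(u,\theta)$.*

**Remark 2.4.** In Theorem 2.3(B) the competing solution need not be adapted. In (C) it need not have any derivatives, so it may be as rough as the convex integration solutions of [GK]. Part (A) is false without noise, see Proposition 6.2.

**Remark 2.5.** The exceptional events depend on the data. We do not know whether one event serves for all data, as it does in [ALL]. We also do not treat degenerate $a$ or domains with boundary.

## 3. Davie estimates

Fix $T>0$. Under the assumptions of Theorem 2.2, Lemma A.1 gives an adapted maximal classical solution on a random interval $[0,\zeta)$. Let $D$ be a number such that

$$
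\|u_0\|_2+\|\omega_0\|_{2,\infty}+\|\theta_0\|_{2,\infty}+\sup_{t\le T}\big(\|f_t\|_{2,\infty}+\|\nabla f_t\|_{2,\infty}+\|g_t\|_{2,\infty}\big)\le D.
$$

No derivative of $\theta_0$ enters $D$. By (2.2) and the energy inequality,

$$
\|\theta_t\|_{2,\infty}+\|u_t\|_2\le C(D),\qquad t<\zeta\wedge T.\tag{3.1}
$$

The stopping times $\zeta_n=T\wedge\inf\{t:\|\nabla\theta_t\|_\infty\ge n\}$ are smaller than $\zeta$ and increase to $\zeta\wedge T$.

**Proposition 3.1.** *For every $p\in[2,\infty)$,*

$$
\mathbb E\sup_{t<\zeta\wedge T}\Big(\Big\|\int_0^t(\partial_1\theta_r)\circ X_r\,\mathrm dr\Big\|_p+\|\omega_t\|_p\Big)\le C(p,D).
$$

The second estimate holds for all transported functions simultaneously, at the price of a logarithm.

**Proposition 3.2.** *Let $(u,\theta)$ be an adapted Yudovich solution on $[0,T]$ with deterministic data. Let $L$ be a Fourier multiplier, possibly matrix valued, whose symbol is bounded by $|\xi|$. Define operators on $L^2$ by*

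$$
\mathcal O^N_t\varphi=\int_0^t\big(\Pi_NL(\varphi\circ\Phi_r^{-1})\big)\circ X_r\,\mathrm dr .
$$

*There is an almost surely finite random variable $\Xi$ such that*

$$
\sup_{t\le T}\|\mathcal O^N_t\|_{L^2\to L^2}\le\Xi\log N\qquad\text{for all integers }N\ge2.
$$

We need two lemmas. For a Fourier multiplier $S$, write $[u\cdot\nabla,S]h=u\cdot\nabla Sh-\operatorname{div}S(uh)$.

**Lemma 3.3.** *Let $u$ be the velocity of an adapted Yudovich solution. Let $h$ be an adapted solution of*

$$
\mathrm dh+u\cdot\nabla h\,\mathrm dt+\nabla h\circ\mathrm dW=k\,\mathrm dt
$$

*in the sense of (2.1). Suppose that $t\mapsto S\tilde h_t$ is locally bounded in $C^{2,\alpha}$ and locally Lipschitz in $C^\alpha$. If $Y$ is adapted and $\dot Y_r=u_r(Y_r)$ for $r\ge s$, then*

$$
\begin{aligned}
\int_s^t\big((1-\mathcal A)Sh_r\big)(Y_r)\,\mathrm dr={}&Sh_s(Y_s)-Sh_t(Y_t)-\int_s^t\nabla Sh_r(Y_r)\cdot\mathrm dW_r\\
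&+\int_s^t\big(Sh_r+Sk_r+[u_r\cdot\nabla,S]h_r\big)(Y_r)\,\mathrm dr .
\end{aligned}\tag{3.2}
$$

*Proof.* The adapted function $F(t,z)=S\tilde h_t(z)$ has finite variation in $t$. Itô's formula therefore applies to $Sh_t(Y_t)=F(t,Y_t-W_t)$ with no cross-variation term. Since $S$ commutes with translations, it gives

$$
\mathrm d\big(Sh_t(Y_t)\big)=\big(\mathcal ASh_t+Sk_t+[u_t\cdot\nabla,S]h_t\big)(Y_t)\,\mathrm dt-\nabla Sh_t(Y_t)\cdot\mathrm dW_t .
$$

Rearranging yields (3.2). ∎

By Schauder estimates, the lemma applies with $S=G$ or $S=\mathcal R$ when $u,h,k$ are locally bounded in $\mathcal X^\alpha$. It also applies when $h$ is bounded in $L^2$, $k=0$, and the symbol of $S$ is bounded with compact support.

**Lemma 3.4.** *The operator $\mathcal R$ is bounded on $L^p$ for $1\le p\le\infty$, and $\nabla\mathcal R$ is bounded on $L^p$ for $1<p<\infty$. If $u,h\in\mathcal X^\alpha$ and $\operatorname{div}u=0$, then*

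$$
\|[u\cdot\nabla,\mathcal R]h\|_p\le C\|\omega\|_4\|h\|_p,\qquad 2\le p\le\infty.
$$

*Proof.* Up to a linear change of variables, the kernel $\mathsf g$ of $G$ is a Bessel kernel. Hence $|\nabla^j\mathsf g(z)|\le C|z|^{-j}e^{-c|z|}$ for $j=1,2$. Thus $\mathcal R$ has an integrable kernel and $\nabla\mathcal R$ is a Calderón–Zygmund operator. Moreover,

$$
[u\cdot\nabla,\mathcal R]h(x)=\int\nabla\partial_1\mathsf g(x-y)\cdot\big(u(x)-u(y)\big)h(y)\,\mathrm dy .
$$

Morrey's inequality gives $|u(x)-u(y)|\le C\|\omega\|_4|x-y|^{1/2}$. Since $|z|^{-3/2}e^{-c|z|}$ is integrable on $\mathbb R^2$, Young's inequality concludes the proof. ∎

**Proof of Proposition 3.1.** Apply (3.2) with $S=\mathcal R$, $h=\theta$ and $Y=X(x)$, noting that $(1-\mathcal A)\mathcal R=\partial_1$. Put

$$
M_t(x)=\int_0^{t\wedge\zeta_n}\nabla\mathcal R\theta_r(X_r(x))\cdot\mathrm dW_r .
$$

All other terms of (3.2) are continuous in $(t,x)$, so $M$ has a continuous version for which the identity holds everywhere. Since $X_r$ preserves measure, the Burkholder–Davis–Gundy (BDG) inequality and Hölder's inequality give

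$$
\mathbb E\int\sup_t|M_t(x)|^p\,\mathrm dx\le C\,\mathbb E\int_0^{\zeta_n}\|\nabla\mathcal R\theta_r\|_p^p\,\mathrm dr\le C(p,D).
$$

By (3.1) and Lemma 3.4, for $t\le\zeta_n$,

$$
\Big\|\int_0^t(\partial_1\theta_r)\circ X_r\,\mathrm dr\Big\|_p\le C(D)\Big(1+\int_0^t\|\omega_r\|_4\,\mathrm dr\Big)+\|M_t\|_p .
$$

Integrating (1.2) along $X$ shows that $\|\omega_t\|_p$ obeys the same bound, with a larger $C(D)$. For $p=4$, Gronwall's lemma gives

$$
\sup_{t\le\zeta_n}\|\omega_t\|_4\le C(D)\big(1+\sup_t\|M_t\|_4\big).
$$

Insert this in the bound for general $p$, take expectations and let $n\to\infty$. ∎

**Proof of Proposition 3.2.** It suffices to treat scalar $L$. Put $S=\Pi_NLG$. Both $S$ and $\nabla S$ are bounded on $L^2$ uniformly in $N$, so $[u\cdot\nabla,S]$ has norm at most $C\|u\|_\infty$.

Apply (3.2) to $h_r=\varphi\circ\Phi_r^{-1}$ for $\varphi$ in a countable dense subset of $L^2$. We find that, up to an operator of norm at most $C(1+\sup_{t\le T}\|u_t\|_\infty)$,

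$$
-\mathcal O^N_t\quad\text{equals}\quad\sum_{j=1}^2\int_0^tH^j_r\,\mathrm dW^j_r .
$$

Here $H^j_r$ has kernel $\mathsf k_j(X_r(x)-\Phi_r(y))$, and $\mathsf k_j$ is the convolution kernel of $\partial_jS$. Let $\bar H^j_r$ be the operator with kernel $\mathsf k_j(x-y-W_r)$. We claim that, for even $q\ge4$, both $\mathcal M=\int\bar H^j\,\mathrm dW^j$ and $\mathcal M=\int(H^j-\bar H^j)\,\mathrm dW^j$ satisfy

$$
\Big(\mathbb E\sup_{t\le T}\|\mathcal M_t\|_{L^2\to L^2}^q\Big)^{1/q}\le CqN^{4/q}.\tag{3.3}
$$

*Step 1.* The first integral is the Fourier multiplier $\hat{\mathsf k}_j(\xi)m_t(\xi)$, where $m_t(\xi)=\int_0^te^{-i\xi\cdot W_r}\,\mathrm dW_r^j$. The BDG constant is $O(\sqrt q)$, and so is the $L^q(\mathbb P)$ norm of $\sup_{t\le T}|W_t|$. Hence $\sup_t(|m_t(\xi)|+|\nabla m_t(\xi)|)$ has $L^q(\mathbb P)$ norm at most $Cq$, uniformly in $\xi$.

Cover $\{|\xi|\le N\}$ by $CN^2$ unit squares. On each square use the embedding $W^{1,q}\subset W^{1,4}\subset L^\infty$, whose constant does not depend on $q$. This proves (3.3) for the first integral.

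*Step 2.* The operator $H^j_r-\bar H^j_r$ has norm at most $C$, and it is Hilbert–Schmidt. To see this, add and subtract the kernel $\mathsf k_j(x-\Phi_r(y))$. Since $\Phi_r$ preserves measure,

$$
\|H^j_r-\bar H^j_r\|_{\mathrm{HS}}\le\|\nabla\mathsf k_j\|_2\big(\|X_r-\mathrm{id}\|_2+\|\Phi_r-\mathrm{id}-W_r\|_2\big)\le CN^2\int_0^T\|u_t\|_2\,\mathrm dt\le CN^2 .
$$

The last constant is deterministic, by the energy inequality. By interpolation, the Schatten norm $\|H^j_r-\bar H^j_r\|_{S_q}$ is at most $CN^{4/q}$.

The function $M\mapsto\|M\|_{S_q}^q=\operatorname{tr}\big((M^*M)^{q/2}\big)$ is a polynomial on the space of Hilbert–Schmidt operators. By Hölder's inequality for traces, its second derivative in the direction $H$ is at most $q^2\|M\|_{S_q}^{q-2}\|H\|_{S_q}^2$. Itô's formula shows that the nondecreasing function $y(t)=\mathbb E\|\mathcal M_t\|_{S_q}^q$ satisfies

$$
y(T)\le Cq^2N^{8/q}\,y(T)^{1-2/q}.
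$$

Together with Doob's inequality, this gives (3.3) for the second integral.

*Step 3.* Let $q$ be the least even integer with $q\ge4+2\log N$. Then $N^{4/q}\le e^2$. By Markov's inequality, the supremum in (3.3) exceeds $e^3Cq$ with probability at most $e^{-q}\le N^{-2}$. The Borel–Cantelli lemma completes the proof. ∎

## 4. Flow and vorticity estimates

The next result allows the drift to depend on the past of the noise in an arbitrary way. Drifts of the form $b(x-W_t)$ are excluded by the Lipschitz condition in time.

**Proposition 4.1.** *Let $p\in(2,\infty)$, $\mathbb L=L^p\cap L^{2p}$ and $\mathbb W=W^{1,p}\cap W^{1,2p}$. Let $b$ be an adapted divergence-free vector field which is almost surely log-Lipschitz in space, uniformly on $[0,T]$. Suppose that, for a deterministic $R$,*

$$
\|b_t\|_{\mathbb W}\le R,\qquad\|b_t-b_s\|_{\mathbb L}\le R|t-s|,\qquad s,t\in[0,T].
$$

*Then the flow of $\mathrm d\Phi_t=b_t(\Phi_t)\,\mathrm dt+\mathrm dW_t$ satisfies*

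$$
\mathbb E\sup_{t\le T}\|\nabla\Phi_t-I\|_{W^{1,p}}^p\le C(p,R).
$$

*Proof.* Mollification in space preserves the hypotheses, and the flows of the mollified fields converge uniformly to $\Phi$. By lower semicontinuity and Fatou's lemma, we may assume that $b$ is mollified. All functions constructed below are then smooth in space with bounded derivatives.

*Step 1. A change of frame.* For $\lambda\ge1$ put $G_\lambda=(\lambda-\mathcal A)^{-1}$. Then

$$
\|G_\lambda h\|_{\mathbb W}\le C\lambda^{-1/2}\|h\|_{\mathbb L},\qquad\|\nabla G_\lambda h\|_{\mathbb W}\le C\|h\|_{\mathbb L}.
$$

The space $\mathbb W$ is an algebra contained in $L^\infty$. For $\lambda=\lambda(p,R)$ large, the map $V\mapsto G_\lambda((I+V)\nabla b_t)$ is thus a contraction of ratio $1/2$ on matrix fields in $\mathbb W$. Its fixed point $V_t$ is adapted. Increasing $\lambda$ if necessary, we have

$$
(\lambda-\mathcal A)V_t=(I+V_t)\nabla b_t,\qquad\|V_t\|_\infty\le\tfrac12,\qquad\|V_t\|_{\mathbb W}+\|\nabla V_t\|_{\mathbb W}\le C.\tag{4.1}
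$$

With $c=b_t-b_s$,

$$
V_t-V_s=G_\lambda\big((V_t-V_s)\nabla b_t\big)+G_\lambda\big((I+V_s)\nabla c\big).
$$

Now $(I+V_s)\partial_jc=\partial_j((I+V_s)c)-(\partial_jV_s)c$, and $\nabla V_s$ is bounded. The last term in the display therefore has $\mathbb W$ norm at most $C\|c\|_{\mathbb L}$. It follows that $V$ is Lipschitz in time with values in the reflexive space $\mathbb W$, so $\|\partial_tV_t\|_{\mathbb W}\le C$ for almost every $t$.

*Step 2. An equation with bounded coefficients.* The Jacobian $J_t=\nabla\Phi_t$ solves $\dot J_t=\nabla b_t(\Phi_t)J_t$. Set $K_t=(I+V_t(\Phi_t))J_t$ and $W^0_t=t$. In Itô's formula for $K$, the term containing $\nabla b$ cancels by (4.1), and we obtain

$$
\mathrm dK_t=\sum_{j=0}^2A^j_t(\Phi_t)K_t\,\mathrm dW^j_t,\tag{4.2}
$$

where

$$
A^0=(\partial_tV+b\cdot\nabla V+\lambda V)(I+V)^{-1},\qquad A^j=(\partial_jV)(I+V)^{-1}\quad(j=1,2).
$$

By Step 1, $A=(A^0,A^1,A^2)$ is bounded in $\mathbb W$, and hence in $L^p\cap L^\infty$, by a constant $C(p,R)$.

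*Step 3. Moments.* For fixed $x$ and $m\in\{p,4p\}$, the BDG inequality and Gronwall's lemma give

$$
\mathbb E\sup_t|K_t(x)-I|^m\le C\,\mathbb E|V_0(x)|^m+C\,\mathbb E\int_0^T|A_t(\Phi_t(x))|^m\,\mathrm dt .
$$

Since $\Phi_t$ preserves measure, the right-hand side has integral at most $C$ in $x$. Next, differentiate (4.2) in $x$ and use $|J|\le2|K|$. The same argument gives

$$
\mathbb E\sup_t|\nabla K_t(x)|^p\le C\,\mathbb E|\nabla V_0(x)|^p+C\,\mathbb E\int_0^T|\nabla A_t(\Phi_t(x))|^p|K_t(x)|^{2p}\,\mathrm dt .
$$

This too has integral at most $C$, because

$$
s^p|K|^{2p}\le C\big(s^p+s^{2p}+|K-I|^{4p}\big),\qquad s\ge0.\tag{4.3}
$$

Finally,

$$
|J-I|\le C\big(|K-I|+|V(\Phi)|\big),\qquad|\nabla J|\le C\big(|\nabla K|+|\nabla V(\Phi)||K|^2\big).
$$

One more use of (4.3) proves the claim. ∎

**Corollary 4.2.** *For the maximal classical solution,*

$$
\mathbb P\Big(\sup_{t<\zeta\wedge T}\|\nabla\Phi_t\|_\infty>\ell\Big)\to0\qquad\text{as }\ell\to\infty,
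$$

*uniformly over data and forces with the same bound $D$.*

*Proof.* For large $R$, let $\tau=\zeta_n\wedge\inf\{t:\|\omega_t\|_4+\|\omega_t\|_8>R\}$. By (1.4), (3.1) and the equation $\partial_tu=\mathsf P(\theta e_2+f-u\cdot\nabla u)$, the field $b_t=u_{t\wedge\tau}$ satisfies the hypotheses of Proposition 4.1 with $p=4$ and a bound depending on $R$ and $D$ only.

Proposition 3.1 gives $\mathbb P(\tau<\zeta_n)\le C(D)/R$. Since $W^{1,4}\subset L^\infty$, letting $n\to\infty$ shows that the probability in question is at most $C(D)/R+C(R,D)\ell^{-4}$. ∎

This suffices for Theorem 2.2. For Theorem 2.3 we also need an $L^\infty$ bound on $\omega$ which uses only a small fractional derivative of $\theta_0$. Fix $\sigma\in(0,1]$, put $\varepsilon=\sigma/5$, and define

$$
\varphi^\sharp(x)=\sup_{r>0}\frac1{r^2(r\wedge1)^{\varepsilon}}\int_{|y-x|\le r}|\varphi(y)-\varphi(x)|\,\mathrm dy .
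$$

**Lemma 4.3.** *Let $\varphi\in H^\sigma\cap L^\infty$.*

*(i) $\|\varphi^\sharp\|_2+\|\varphi^\sharp\|_8\le C(\|\varphi\|_{H^\sigma}+\|\varphi\|_\infty)$.*

*(ii) If $\Psi$ is an $R$-Lipschitz measure-preserving bijection and $R\ge1$, then $(\varphi\circ\Psi)^\sharp\le R^3\,\varphi^\sharp\circ\Psi$.*

*(iii) $|\varphi(x)-\varphi(y)|\le C|x-y|^\varepsilon(\varphi^\sharp(x)+\varphi^\sharp(y))$.*

*(iv) If $\varphi\in\mathcal X^\alpha$ and $Q=\nabla\mathcal R\varphi$, then $|Q|\le C\varphi^\sharp$ and $|Q(x)-Q(y)|\le C|x-y|^\varepsilon(\varphi^\sharp(x)+\varphi^\sharp(y))$.*

*Proof.* For (i), the radii $r\ge1$ are controlled by $|\varphi|$ and its maximal function. For $q\in\{2,8\}$ and $|z|\le1$, interpolation gives

$$
\|\varphi(\cdot+z)-\varphi\|_q\le C|z|^{\sigma/4}(\|\varphi\|_{H^\sigma}+\|\varphi\|_\infty).
$$

Since $\varepsilon<\sigma/4$, we may bound the supremum over $r\le1$ by the sum over dyadic radii.

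Part (ii) is a change of variables. Part (iii) follows by averaging $|\varphi(x)-\varphi(z)|+|\varphi(z)-\varphi(y)|$ over $|z-x|\le|x-y|$.

For (iv), the symbol of $\nabla\mathcal R$ is smooth, of order zero, and vanishes at the origin. A Littlewood–Paley decomposition gives $Q=\sum_{j\ge0}k_j*\varphi$, where $\int k_j=0$ and

$$
|k_j(z)|+2^{-j}|\nabla k_j(z)|\le C2^{2j}(1+2^j|z|)^{-4}.
$$

Subtract $\varphi(x)$ inside the convolution and sum over dyadic annuli around $x$. This yields $|k_j*\varphi(x)|\le C2^{-j\varepsilon}\varphi^\sharp(x)$ and, when $2^j|x-y|\le1$,

$$
|k_j*\varphi(x)-k_j*\varphi(y)|\le C2^{j(1-\varepsilon)}|x-y|\,\varphi^\sharp(x).
$$

Summing in $j$ proves (iv). ∎

**Proposition 4.4.** *Let $f=g=0$. For adapted classical solutions on $[0,T]$,*

$$
\mathbb P\Big(\sup_{t\le T}\|\omega_t\|_\infty>\Lambda\Big)\to0\qquad\text{as }\Lambda\to\infty,
$$

*uniformly over data which have the bound $D$ and satisfy $\|\theta_0\|_{H^\sigma}\le D$.*

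*Proof.* For large $R$ and $\Lambda$ put

$$
\tau_R=T\wedge\inf\{t:\|\omega_t\|_4+\|\nabla\Phi_t\|_\infty>R\},\qquad\tau=\tau_R\wedge\inf\{t:\|\omega_t\|_\infty\ge\Lambda\}.
$$

Constants below depend on $R,D,\sigma$, but not on $\Lambda$. A $2\times2$ matrix of determinant one has the same norm as its inverse, so $\Phi_t^{-1}$ is $R$-Lipschitz for $t\le\tau$. Let $X^s$ be the flow of $u$ started at time $s$.

*Step 1. A Krylov estimate for the relative motion.* For $\varphi\in C_c^\infty$, apply (3.2) with $S=G$, $h_r=\varphi\circ\Phi_r^{-1}$ and $Y=X^s(x)$. The operator $G$ maps $L^4$ into $W^{1,\infty}$. Also $\|h_r\|_4=\|\varphi\|_4$, and $\|u_r\|_\infty\le C$ up to time $\tau$. Hence, for $s\le t\le T$,

$$
\mathbb E_t\int_t^T\mathbf 1_{r<\tau}\,\varphi\big(\Phi_r^{-1}(X^s_r(x))\big)\,\mathrm dr\le C\|\varphi\|_4.\tag{4.4}
$$

After integration over an event in $\mathcal F_t$, this says that an occupation measure has a density in $L^{4/3}$. So (4.4) extends to nonnegative Borel $\varphi$.

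For an interval $E=[s,s']\subset[0,T]$ define

$$
A_E(x)=\int_E\mathbf 1_{r<\tau}\,\theta_0^\sharp\big(\Phi_r^{-1}(X^s_r(x))\big)^2\,\mathrm dr .
$$

Write $A_E(x)^n$ as $n!$ times an integral over ordered times, and apply (4.4) to $\varphi=(\theta_0^\sharp)^2$ in the last $n-1$ variables. By Lemma 4.3(i), this gives $\mathbb EA_E(x)^n\le C_n\mathbb EA_E(x)$. Both flows preserve measure, so

$$
\int\mathbb EA_E(x)^n\,\mathrm dx\le C_n|E|.\tag{4.5}
$$

*Step 2. Short intervals.* Suppose that $|E|\le1/\Lambda$. Up to time $\tau$, the log-Lipschitz constant of $u$ is at most $C\Lambda$. There is therefore $\delta>0$, independent of $\Lambda$, such that

$$
|X^s_r(x)-X^s_r(y)|\le C|x-y|^\delta\qquad\text{for }r\in E,\ r\le\tau,\ |x-y|\le1.
$$

For $t\in E$ let

$$
M^E_t(x)=\int_s^t\mathbf 1_{r<\tau}\,\nabla\mathcal R\theta_r(X_r^s(x))\cdot\mathrm dW_r,
$$

in its continuous version. By Lemma 4.3(ii), (iv) and the BDG inequality, for $|x-y|\le1$,

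$$
\begin{aligned}
\mathbb E\sup_t|M_t^E(x)|^{2n}&\le C_n\mathbb EA_E(x)^n,\\
\mathbb E\sup_t|M^E_t(x)-M^E_t(y)|^{2n}&\le C_n|x-y|^{2n\varepsilon\delta}\big(\mathbb EA_E(x)^n+\mathbb EA_E(y)^n\big).
\end{aligned}
$$

Fix $n$ with $n\varepsilon\delta>2$, so that $W^{\varepsilon\delta/2,\,2n}(\mathbb R^2)\subset L^\infty$. Insert the two bounds in the Sobolev–Slobodeckij norm and use (4.5). We obtain

$$
\mathbb E\sup_{t\in E}\|M_t^E\|_\infty^{2n}\le C|E|.
$$

*Step 3. Summation.* Put $\Gamma=\omega+\mathcal R\theta$. By (1.2) and (3.2), for $t\in E$ with $t\le\tau$,

$$
\Gamma_t\circ X^s_t=\Gamma_s+\int_s^t\big(\mathcal R\theta_r+[u_r\cdot\nabla,\mathcal R]\theta_r\big)\circ X^s_r\,\mathrm dr-M_t^E .
$$

The integrand is bounded by $C$, by Lemma 3.4. Divide $[0,T]$ into at most $C\Lambda$ intervals of length at most $1/\Lambda$ and add the resulting bounds:

$$
\mathbb E\sup_{t\le\tau}\|\omega_t\|_\infty\le C+C\Lambda^{1-1/(2n)}.
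$$

By Markov's inequality, the probability in the statement is at most $\mathbb P(\tau_R<T)+C\Lambda^{-1/(2n)}$. Let $\Lambda\to\infty$ and then $R\to\infty$, using Proposition 3.1 and Corollary 4.2. ∎

## 5. Proof of main results

Theorem 2.2 follows from the bound on $\nabla\Phi$. For Theorem 2.3 we need two comparison results. The first concerns adapted solutions and yields both existence and weak–strong uniqueness. The second is an argument along a fixed path. In both, $f=g=0$ and we write

$$
v=\bar u-u,\qquad\eta=\bar\theta-\theta.
$$

**Proposition 5.1.** *Let $(u,\theta)$ be an adapted Yudovich solution and $(\bar u,\bar\theta)$ an adapted admissible weak solution, both with deterministic data. Let $\tau\le T$ be a stopping time such that the norms $\|\cdot\|_{2,\infty}$ of $u,\omega,\theta,\bar u,\bar\theta$ are at most $R$ on $[0,\tau]$. Put $\mathcal E_t=\|v_t\|_2^2+\|\eta_t\|_{H^{-1}}^2$. There are $C,\delta>0$, depending only on $R,a,T$, such that*

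$$
\mathbb E\sup_{t\le\tau}\mathcal E_t\le C\mathcal E_0^\delta.
$$

*Proof.* We work on $[0,\tau]$ and put $\psi=G\eta$. The quantities $\|\psi\|_{H^1}^2$, $\langle\eta,\psi\rangle$ and $\|\eta\|_{H^{-1}}^2$ are comparable.

The field $u$ is bounded in $H^1$ and Lipschitz in time in $L^2$, so it may be used as a test function for $\bar u$. Admissibility gives

$$
\|v_t\|_2^2\le\|v_0\|_2^2+2\int_0^t\big(\langle\eta e_2,v\rangle-\langle v\cdot\nabla u,v\rangle\big)\,\mathrm dr.\tag{5.1}
$$

The difference of the temperature fluxes is $u\eta+v\bar\theta$. Since $\langle\eta,\psi\rangle$ is translation invariant, (2.1) yields

$$
\frac{\mathrm d}{\mathrm dt}\langle\eta,\psi\rangle=2\langle u\eta+v\bar\theta,\nabla\psi\rangle\le C\int|\nabla u||\nabla\psi|^2\,\mathrm dx+C\mathcal E.\tag{5.2}
$$

For the inequality we wrote $\eta=(1-\mathcal A)\psi$, integrated by parts and used $\operatorname{div}u=0$.

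The buoyancy term $\langle\eta e_2,v\rangle$ in (5.1) is not controlled by $\mathcal E$, but its time integral is. Indeed,

$$
\mathrm d\psi=\big(\psi-\eta-G\operatorname{div}(u\eta+v\bar\theta)\big)\,\mathrm dt-\nabla\psi\cdot\mathrm dW
$$

in $L^2$, while $v$ is Lipschitz in time in $H^{-1}$. The product rule, justified by mollifying $\psi$, gives

$$
\mathrm d\langle\psi e_2,v\rangle=\big(\rho-\langle\eta e_2,v\rangle\big)\,\mathrm dt-\sum_j\langle\partial_j\psi\,e_2,v\rangle\,\mathrm dW^j,\tag{5.3}
$$

where

$$
\rho=\big\langle\big(\psi-G\operatorname{div}(u\eta+v\bar\theta)\big)e_2,v\big\rangle+\langle\psi e_2,\partial_tv\rangle.
$$

Multiplication by $u\in W^{1,4}$ is bounded on $H^1$, hence on $H^{-1}$. Also

$$
\partial_tv=\mathsf P\big(\eta e_2-\operatorname{div}(v\otimes\bar u+u\otimes v)\big)
$$

has $H^{-1}$ norm at most $C\mathcal E^{1/2}$. Therefore $|\rho|\le C\mathcal E$.

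The function $|v|^2+|\nabla\psi|^2$ is bounded by $C$. Hölder's inequality and (1.4), with $p=2\log(e+1/\mathcal E)$, give

$$
\int|\nabla u|\big(|v|^2+|\nabla\psi|^2\big)\,\mathrm dx\le Cp\,\mathcal E^{1-1/p}\le C\mu(\mathcal E).
$$

Substitute (5.3) in (5.1), use $2|\langle\psi e_2,v\rangle|\le\frac12\|v\|_2^2+2\|\psi\|_2^2$, and add a large multiple of the integral of (5.2). The result is

$$
\mathcal E_{t\wedge\tau}\le C\mathcal E_0+C\int_0^{t\wedge\tau}\mu(\mathcal E_r)\,\mathrm dr+\mathcal N_t,\tag{5.4}
$$

where $\mathcal N$ is a martingale with $\mathcal N_0=0$ and $\mathrm d[\mathcal N]_t\le C\mathbf 1_{t<\tau}\mathcal E_t^2\,\mathrm dt$.

By Jensen's inequality, $y(t)=\mathbb E\mathcal E_{t\wedge\tau}$ satisfies $y(t)\le C\mathcal E_0+C\int_0^t\mu(y)$. Osgood's lemma gives $y\le C\mathcal E_0^{2\delta}$ on $[0,T]$ for some $\delta>0$. Since $\mathcal E\le C$, taking the supremum in (5.4) and applying the BDG inequality proves the claim. ∎

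**Proposition 5.2.** *Fix a path of $W$ and a Yudovich solution $(u,\theta)$ on $[0,T]$ with $\theta_0\in H^\sigma\cap L^\infty$. Suppose that:*

*(i) the maps $\Phi_t$ are $C^1$ diffeomorphisms with uniformly bounded gradients;*

*(ii) the bound of Proposition 3.2 holds for the multiplier $L\Psi=\mathsf P(e_2\operatorname{div}\Psi)$.*

*Then every Yudovich solution $(\bar u,\bar\theta)$ on $[0,T]$ with the same data equals $(u,\theta)$.*

*Proof.* Constants may depend on the path and on both solutions, but not on $N$. Let $J_t=\nabla\Phi_t$ and $\ell=\log N$, with $N\ge3$.

*Step 1. The temperature difference.* Define

$$
Z_t=-J_t\int_0^tJ_r^{-1}\,(\bar\theta_rv_r)\circ\Phi_r\,\mathrm dr .
$$

This field is bounded in $L^2\cap L^\infty$, vanishes at time zero, and satisfies

$$
\partial_tZ=(\nabla u\circ\Phi)Z-(\bar\theta v)\circ\Phi.\tag{5.5}
$$

For $\varphi\in C_c^1$, the function $\varphi(\Phi_t^{-1}(x+W_t))$ is Lipschitz in $(t,x)$ and is transported by $u_t(\cdot+W_t)$. Testing both temperature equations with it gives

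$$
\langle\eta_t,\varphi\circ\Phi_t^{-1}\rangle=\int_0^t\big\langle\bar\theta_rv_r,\nabla(\varphi\circ\Phi_r^{-1})\big\rangle\,\mathrm dr=-\langle J_t^{-1}Z_t,\nabla\varphi\rangle .
$$

Taking $\varphi=\phi\circ\Phi_t$ with $\phi\in C_c^\infty$, we conclude that

$$
\eta_t=\operatorname{div}(Z_t\circ\Phi_t^{-1}).\tag{5.6}
$$

Both temperatures are compositions of $\theta_0$ with measure-preserving maps that are uniformly Hölder continuous at distances at most one. By Lemma 4.3(i), (iii), there is $c\in(0,1)$ such that $\|\eta_t(\cdot+z)-\eta_t\|_2\le C|z|^c$ for $|z|\le1$. Consequently,

$$
\|(1-\Pi_N)\eta_t\|_2\le CN^{-c}.\tag{5.7}
$$

*Step 2. The velocity difference.* Since $\operatorname{div}(u\cdot\nabla v)=\operatorname{div}(v\cdot\nabla u)$, we have

$$
\partial_tv+u\cdot\nabla v=\mathsf P(\eta e_2)+F,\qquad F=(1-\mathsf P)(v\cdot\nabla u)-\mathsf P(v\cdot\nabla\bar u).
$$

Each term is bounded in $L^2$, and integration along $X$ gives

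$$
v_t\circ X_t=\int_0^t\big(\mathsf P(\eta_re_2)+F_r\big)\circ X_r\,\mathrm dr .
$$

By (5.6) and an integration by parts in time,

$$
\int_0^t\big(\Pi_N\mathsf P(\eta_re_2)\big)\circ X_r\,\mathrm dr=\int_0^t(\mathcal O_t^N-\mathcal O_r^N)\,\partial_rZ_r\,\mathrm dr .
$$

By assumption (ii), its $L^2$ norm is at most $C\ell\,y(t)$, where $y(t)=\int_0^t\|\partial_rZ_r\|_2\,\mathrm dr$.

*Step 3. Conclusion.* Let $B$ be one of $|\nabla u_t|$, $|\nabla\bar u_t|$, $|\nabla u_t|\circ\Phi_t$. By (1.4), $\|B\|_p\le C_0p$ for $p\ge2$. With $p=4\ell$ and $\Lambda=eC_0p$, we have

$$
\int_{B>\Lambda}B^2\le\Lambda^{2-p}(C_0p)^p=\Lambda^2N^{-4}.
$$

Hence $\|B\phi\|_2\le C\ell\|\phi\|_2+CN^{-1}\|\phi\|_\infty$ for every $\phi\in L^2\cap L^\infty$. Apply this to (5.5) and to $F$. Using $\|Z_t\|_2\le y(t)$, (5.7) and Step 2, we get

$$
\begin{aligned}
y(t)&\le C\int_0^t\big(\ell y(r)+\|v_r\|_2\big)\,\mathrm dr+CN^{-1},\\
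\|v_t\|_2&\le C\ell\int_0^t\|v_r\|_2\,\mathrm dr+C\ell y(t)+CN^{-c}.
\end{aligned}
$$

The function $z(t)=\|v_t\|_2+\ell y(t)$ therefore satisfies $z(t)\le C_1\ell\int_0^tz+C_1\ell N^{-c}$ on $[0,T]$.

Suppose that $v=0$ on $[0,t_0]$, which is true for $t_0=0$. Then $z=0$ there, and Gronwall's lemma gives

$$
\|v_t\|_2\le C_1\ell\,N^{C_1(t-t_0)-c},\qquad t\ge t_0.
$$

Letting $N\to\infty$ shows that $v=0$ up to time $t_0+c/(2C_1)$. Finitely many such steps cover $[0,T]$, and then $\eta=0$ by (5.6). ∎

**Proof of Theorem 2.2.** By Corollary 4.2, $\kappa=\sup_{t<\zeta\wedge T}\|\nabla\Phi_t\|_\infty$ is almost surely finite. The same number bounds $\|\nabla\Phi_t^{-1}\|_\infty$. From (2.2),

$$
\sup_{t<\zeta\wedge T}\|\nabla\theta_t\|_\infty\le\kappa\|\nabla\theta_0\|_\infty+T\kappa^2\sup_{t\le T}\|\nabla g_t\|_\infty<\infty.
$$

Lemma A.1(i) now gives $\zeta>T$ almost surely. Since $T$ is arbitrary, $\zeta=\infty$. The remaining assertions are parts (ii)–(iv) of that lemma. ∎

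**Proof of Theorem 2.3.** *Step 1. Existence.* Mollify the data, and let $(u^n,\theta^n)$ be the global classical solutions given by Theorem 2.2. The mollified data satisfy the hypotheses of Propositions 3.1 and 4.4 with a common $D$. Thus $\sup_{t\le T}\|\omega_t^n\|_{2,\infty}$ is bounded in probability, uniformly in $n$.

Apply Proposition 5.1 to two of these solutions, stopped when one of the two vorticity norms exceeds a large level. It shows that $(u^n,\theta^n)$ is Cauchy in probability in $C([0,T];L^2\times H^{-1})$. A subsequence converges almost surely, for every $T$, to a process $(u,\theta)$ adapted to the filtration of $W$.

By Fatou's lemma, $\liminf_n\sup_{t\le T}\|\omega^n_t\|_{2,\infty}$ is almost surely finite. Lower semicontinuity then bounds $\omega$ in $L^2\cap L^\infty$, and (3.1) also passes to the limit. Strong convergence of $u^n$ and weak convergence of $\theta^n$ in $L^2$ allow us to pass to the limit in (2.1). So $(u,\theta)$ is a Yudovich solution.

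*Step 2. The flow.* Stop $u$ when $\|\omega_t\|_{2,\infty}$ first exceeds a large $R$. By lower semicontinuity, the bound $R$ holds up to and including this time. As in Corollary 4.2, the stopped field satisfies the hypotheses of Proposition 4.1, now for every $p\in(2,\infty)$.

Letting $R\to\infty$, we find that $\nabla\Phi_t-I$ is almost surely locally bounded in time in $W^{1,p}\subset C^{1-2/p}$. A measure-preserving $C^1$ homeomorphism has Jacobian determinant of modulus one, so $\Phi_t$ is a diffeomorphism. This proves (A).

*Step 3. Uniqueness.* By Step 2 and Proposition 3.2, the assumptions of Proposition 5.2 hold for all $T$ on one event of full probability. This event is defined in terms of $(u,\theta)$ alone, which proves (B). For (C), apply Proposition 5.1 with $\mathcal E_0=0$, stopping when one of the norms exceeds $R$, and let $R\to\infty$. ∎

## 6. Wider implications

Throughout this section $f=g=0$.

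### 6.1. Temperature patches

A bounded patch of hot fluid lies below cold fluid along its upper boundary, so that part of the interface is Rayleigh–Taylor unstable.

**Corollary 6.1.** *Let $U$ be a bounded domain with $C^{1,\beta}$ boundary, $\beta\in(0,1)$. Let $\theta_0=\mathbf 1_U$ and let $u_0$ be as in Theorem 2.3. Almost surely, for all $t\ge0$, the vorticity $\omega_t$ is bounded and $\theta_t$ is the indicator function of a domain with $C^{1,\beta}$ boundary.*

*Proof.* We have $\mathbf 1_U\in H^\sigma$ for $\sigma<1/2$. Apply Theorem 2.3(A) and note that $\theta_t=\mathbf 1_{\Phi_t(U)}$ by (2.2). ∎

Even the local version of this statement is due to the noise.

**Proposition 6.2.** *Let $\theta_0=\mathbf 1_U$ with $0<|U|<\infty$. If the path $W$ is replaced by zero, there is no Yudovich solution on any interval $[0,T]$ with $T>0$.*

*Proof.* Suppose that there is one. By (2.2), $\theta$ takes only the values $0$ and $1$. Let $\theta^\epsilon,\omega^\epsilon$ be spatial mollifications and put $D_t=\partial_t+u\cdot\nabla$. By the commutator lemma [DL, Lemma II.1],

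$$
D_t\theta^\epsilon\to0,\qquad D_t\omega^\epsilon-\partial_1\theta^\epsilon\to0\qquad\text{in }L^1_{\mathrm{loc}}.
$$

Let $F(s)=3s^2-2s^3$. Since $\omega^\epsilon$ and $\theta^\epsilon$ are uniformly bounded,

$$
D_t\big(\omega^\epsilon F'(\theta^\epsilon)\big)-\partial_1F(\theta^\epsilon)\to0\qquad\text{in }L^1_{\mathrm{loc}}.
$$

But $F'(\theta)=0$ and $F(\theta)=\theta$, so in the limit $\partial_1\theta=0$ in the sense of distributions. This is impossible, because $\|\theta_t\|_2^2=|U|$ is finite and positive. ∎

### 6.2. Noise in both equations

Let $B$ be a standard Brownian motion in $\mathbb R^m$ and let $\Sigma_1,\Sigma_2$ be constant $2\times m$ matrices. Consider

$$
\begin{aligned}
&\mathrm du+(u\cdot\nabla u+\nabla\pi)\,\mathrm dt+\big((\Sigma_1\circ\mathrm dB)\cdot\nabla\big)u=\theta e_2\,\mathrm dt,\qquad\operatorname{div}u=0,\\
&\mathrm d\theta+u\cdot\nabla\theta\,\mathrm dt+(\Sigma_2\circ\mathrm dB)\cdot\nabla\theta=0 .
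\end{aligned}
$$

Translating both unknowns by $\Sigma_1B_t$ turns this system into (1.1) with $W=(\Sigma_2-\Sigma_1)B$. If $\Sigma_1=\Sigma_2$, we recover the deterministic equations with all their singularities. If $\Sigma_2-\Sigma_1$ has rank two, however small it is, Theorems 2.2 and 2.3 hold. This covers nondegenerate noise in the velocity equation alone, and independent nondegenerate noises in the two equations.

## Appendix A. Classical solutions along a fixed path

The following is the deterministic local theory of [CKN]. The path enters only through translations, which preserve all the norms involved.

**Lemma A.1.** *Under the assumptions of Theorem 2.2, every continuous path $W$ gives a unique maximal classical solution on an interval $[0,\zeta)$, continuous in time with values in $W^{1,\infty}$. Moreover:*

*(i) if $\zeta<\infty$, then $\sup_{t<\zeta}\|\nabla\theta_t\|_\infty=\infty$;*

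*(ii) every admissible weak solution with the same data agrees with it on $[0,\zeta)$;*

*(iii) $H^k$ regularity of the data and forces, for an integer $k\ge3$, is propagated on $[0,\zeta)$;*

*(iv) the event $\{\zeta>t\}$ and the solution on $[0,t]$ are measurable functions of $W|_{[0,t]}$.*

*Proof.* Let $y=\|u\|_{\mathcal X^\alpha}+\|\theta\|_{\mathcal X^\alpha}$. Apply the standard transport estimates [BCD, Chapters 3 and 7] to (1.2) and to the equation

$$
\partial_t\tilde\theta+u_t(\cdot+W_t)\cdot\nabla\tilde\theta=g_t(\cdot+W_t).
$$

Together with the logarithmic interpolation inequality, they give

$$
\begin{gathered}
y(t)\le C+C\int_0^t\big(1+\|\nabla u_r\|_\infty+\|\nabla\theta_r\|_\infty\big)y(r)\,\mathrm dr,\\
\|\nabla u\|_\infty\le C\|u\|_2+C(1+\|\omega\|_\infty)\log(e+y),
\end{gathered}\tag{A.1}
$$

for $t\le T$, with $C$ independent of the path. The first inequality also holds for the $H^k$ norms.

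For existence, start from $u^0=u_0$. Let $\theta^{n+1}$ solve the linear temperature equation with velocity $u^n$, and let $u^{n+1}$ solve the two-dimensional Euler equations with force $\theta^{n+1}e_2+f$. The same transport estimates bound the iterates in $\mathcal X^\alpha$ on an interval whose length depends only on the norms of the data and forces. Successive differences satisfy

$$
\frac{\mathrm d}{\mathrm dt}\|\theta^{n+1}-\theta^n\|_2\le C\|u^n-u^{n-1}\|_2,\qquad
\frac{\mathrm d}{\mathrm dt}\|u^{n+1}-u^n\|_2\le C\|u^{n+1}-u^n\|_2+\|\theta^{n+1}-\theta^n\|_2 .
$$

The iterates thus converge in $C_tL^2$ to a classical solution. It is continuous in $W^{1,\infty}$ by interpolation. Each iterate depends measurably on the past of the path, and continuation of the local solution gives (iv).

If $\|\nabla\theta\|_\infty$ is bounded on a finite interval, then so is $\|\omega\|_\infty$, by (1.2). Then (A.1) and Osgood's lemma bound $y$, and the solution can be continued. This proves (i). The $H^k$ version of (A.1) proves (iii).

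Finally, let $(\bar u,\bar\theta)$ be admissible with the same data, and put $v=\bar u-u$, $\eta=\bar\theta-\theta$. Testing its equations with $u$ and $\tilde\theta$ and using the two energy inequalities gives

$$
\|v_t\|_2^2+\|\eta_t\|_2^2\le2\int_0^t\big(\langle\eta e_2,v\rangle-\langle v\cdot\nabla u,v\rangle-\langle v\cdot\nabla\theta,\eta\rangle\big)\,\mathrm dr .
$$

Gronwall's lemma proves (ii), and with it uniqueness. ∎
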